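\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}

\title{Nondegeneracy of Ginzburg--Landau Vortices of Almost Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the standard degree-$n$ vortex of the planar Ginzburg--Landau equation is nondegenerate for all $n$ outside a set of density zero. At most $O(N^{1-c})$ of the degrees $n\le N$ can be exceptional. The proof shows that an additional Jacobi field forces an arithmetic relation between the degree and the angular frequency, and then counts the integer solutions of this relation.
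\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The Ginzburg--Landau (GL) equation
\begin{equation}\label{gl}
-\Delta u=(1-|u|^2)u,\qquad u:\R^2\to\C,
\end{equation}
describes the core of a quantized vortex. For each integer $n\ge1$ it has a standard solution $u_n=f_n(r)e^{in\theta}$. The profile $f_n$ is the unique positive solution of
\[
f_{rr}+\frac1rf_r-\frac{n^2}{r^2}f+(1-f^2)f=0,\qquad f(0)=0,\quad f(+\infty)=1,
\]
and it is increasing \cite{CEQ,HH}. The linearized operator is
\[
\mathcal L_nv=-\Delta v-(1-f_n^2)v+2u_n\operatorname{Re}(\overline{u_n}v).
\]
The vortex is called \emph{nondegenerate} if
\begin{equation}\label{ker}
\ker_{C^2\cap L^\infty}\mathcal L_n=\operatorname{span}_\R\{iu_n,\partial_{x_1}u_n,\partial_{x_2}u_n\}.
\end{equation}
This is the hypothesis needed to use $u_n$ as a building block in gluing constructions.

For $n=1$, nondegeneracy is classical \cite{dPFK,Mir,PR}. Del Pino, Liu, Musso, Wei and Yang \cite{dP} proved it for $n=2,3$ by means of explicit barriers, and raised the question of higher degrees. They also pointed out a gap in an earlier argument of Beaulieu for general $n$. Rens \cite{Rens} gave a computer-assisted treatment of $n=4$ based on \cite{dP}. Chen, Liu, Wei and Yang \cite{CLWY} proved invertibility within a symmetry class for $n=8,9$, and used it to construct a nonradial solution of \eqref{gl}. To our knowledge, no complete proof of \eqref{ker} was available for infinitely many degrees.

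There is a reason for this. In \cite{CLWY} the degree is deformed continuously and the Morse index changes along the way. Additional Jacobi fields therefore do occur for real values of the parameters, and a proof of \eqref{ker} for large $n$ has to use integrality. Our main result is the following.

\begin{theorem}\label{t:main}
There are constants $c,C>0$ such that, for every $N\ge1$, the vortex $u_n$ is nondegenerate for all but at most $CN^{1-c}$ of the degrees $n\le N$. In particular, \eqref{ker} holds and $\ker_{L^2}\mathcal L_n=\{0\}$ for a set of degrees of density one.
\end{theorem}

The operator $\mathcal L_n$ splits into Fourier blocks. For real $a,b$, the function $a(r)e^{i(n-m)\theta}+b(r)e^{i(n+m)\theta}$ is a Jacobi field when
\begin{equation}\label{block}
\begin{aligned}
-a_{rr}-\tfrac1ra_r+\bigl(\tfrac{(n-m)^2}{r^2}+2f_n^2-1\bigr)a+f_n^2b&=0,\\
-b_{rr}-\tfrac1rb_r+\bigl(\tfrac{(n+m)^2}{r^2}+2f_n^2-1\bigr)b+f_n^2a&=0.
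\end{aligned}
\end{equation}
We call the pair $(n,m)$ \emph{degenerate} if \eqref{block} has a nontrivial bounded solution. For every $n$, the blocks $m=0,1$ contain only the symmetry fields, and the other blocks with $m\ge2n-1$ contain no bounded solution \cite[Sections 2 and 3]{dP}. So \eqref{ker} fails exactly when $(n,m)$ is degenerate for some $2\le m\le2n-2$. The blockwise form of our result reads as follows.

\begin{theorem}\label{t:block}
For each fixed $m\ge2$, only finitely many pairs $(n,m)$ are degenerate. Moreover, there are $\eta\in(0,\frac1{200})$ and $c>0$ such that the following holds for large $N$.
\begin{enumerate}
\item If $2\le m\le N^{1/3+\eta}$, then $(n,m)$ is degenerate for at most $N^{3/5}$ integers $n\in[N,2N]$.
\item If $1\le M\le N^{1/3+\eta}$, the same is true of $(n,2n-M)$.
\item At most $N^{1-c}$ integers $n\in[N,2N]$ belong to a degenerate pair with $N^{1/3+\eta}\le m\le2n-N^{1/3+\eta}$.
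\end{enumerate}
\end{theorem}

We do not prove that the exceptional set is empty, and we make no attempt to compute $c$.

The proof has three main steps. For $m\ll n^{1/3}$, the limit $n\to\infty$ is a hypergeometric equation. It is degenerate exactly when $1+3m^2$ is a square, that is, for $m=4,15,56,\dots$. We show that the correction of order $n^{-2}$ removes this degeneracy. Next, the ranges where $m$ or $2n-m$ is close to $n^{1/3}$ are treated by making $n$ complex and counting zeros of a determinant. For all other modes, degeneracy forces a phase $\Phi(n,m)$ to be extremely close to an integer. The edge of the vortex core contributes to $\Phi$ a term $n^{-1}\log n$ with a positive coefficient. This term makes the graph of $\Phi$ transcendental and keeps it away from straight lines, so that few integer points lie near it.

Several of the tools are borrowed. The expansion of the profile follows the method of Gallo and Pelinovsky \cite{GP} for trapped condensates. The Liouville--Green and Airy approximations are classical \cite{Olver}. The counting rests on the determinant method of Bombieri and Pila \cite{BP}, in the form given by Pila and Wilkie \cite{PW}. Points near a definable set were also counted by Habegger \cite{Hab}.

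The paper is organized as follows. Section~\ref{s:pre} expands $f_n$ and reduces \eqref{block} to a scalar equation. Sections~\ref{s:low}, \ref{s:tr} and~\ref{s:wkb} treat the low, transitional and intermediate modes. Section~\ref{s:count} counts integer points and proves the two theorems.

\section{Expansions of $f_n$ and reduction to a scalar equation}\label{s:pre}

Let $n$ be large and $f=f_n$. We use the notation
\begin{gather*}
t=\log\frac rn,\qquad x=r^2,\qquad w=1-\frac{n^2}{x}=1-e^{-2t},\qquad F=xf^2,\\
\ell=n^{-2/3},\qquad \xi=\frac w\ell,\qquad d=\min\{|t|,1\}+\ell .
\end{gather*}
A prime denotes $\partial_t$. The profile equation is
\begin{equation}\label{prof}
f''=(n^2-x+F)f=x(f^2-w)f.
\end{equation}
With $Y=(S,D)=(a+b,a-b)$, system \eqref{block} becomes $HY=0$, where
\begin{equation}\label{H}
\begin{gathered}
H=-\partial_t^2+V,\qquad V=\begin{pmatrix}U+2F&-\nu\\-\nu&U\end{pmatrix},\\
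U=m^2+n^2-x+F,\qquad\nu=2nm.
\end{gathered}
\end{equation}
The eigenvalues of $V$ are $U+F\pm\Lambda$, with $\Lambda=\sqrt{F^2+\nu^2}$.

All formal series below are truncated at a high but fixed order. A quantity is \emph{negligible} if, for any prescribed $L$, it is $O(n^{-L})$ once that order is large enough. Exponents $C$ in bounds such as $n^C$ or $m^C$ do not depend on the order. Multiplicative constants may depend on it.

\subsection{The profile}
Let $y_0(\xi)$ be the Hastings--McLeod solution of $4\partial_\xi^2y_0=(y_0^2-\xi)y_0$. It is positive and increasing, and it decays like an Airy function at $-\infty$. At $+\infty$ it has an expansion $\xi^{1/2}(1+\sum_{j\ge1}c_j\xi^{-3j})$. Also $\inf(3y_0^2-\xi)>0$. See \cite{HM} and \cite[Section 2]{GP}.

Let $\cS^s$ be the class of smooth functions with two properties. At $-\infty$, each derivative is bounded by $y_0$ times a power of $|\xi|$. At $+\infty$, there is a termwise differentiable expansion in $\xi^{s-j}$, $j\ge0$, with coefficients polynomial in $\log\xi$. Put
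\[
L_+=-4\partial_\xi^2+3y_0^2-\xi,\qquad L_-=-4\partial_\xi^2+y_0^2-\xi.
\]
Then $L_+^{-1}$ maps $\cS^s$ to $\cS^{s-1}$ and creates no logarithms. To see this, solve formally at $+\infty$ and use the maximum principle, with barriers $|\xi|^ky_0$ at $-\infty$. For $s\in\{-\frac32,-\frac12,\frac12,\dots\}$, the formula $-\frac14y_0\int_0^\xi y_0^{-2}\int_{-\infty}y_0g$ gives a right inverse of $L_-$ from $\cS^s$ to $\cS^{s+2}$.

\begin{lemma}\label{l:prof}
There are $y_k\in\cS^{\min(k,3)-5/2}$, $k\ge1$, free of logarithms, such that up to negligible errors
\begin{align}
f&=\ell^{1/2}\sum_{k\ge0}\ell^ky_k(\xi)&&\text{for }w\le\tfrac56,\label{inner}\\
F&=xw+\sum_{j\ge0}n^{-2j}R_j(w)&&\text{for }w\ge\ell^{1-c},\label{outer}
\end{align}
where $c>0$ is arbitrary. Each $R_j$ is a polynomial in $1/w$ of degree at most $3j+2$ that vanishes at $w=1$, and $R_0=1-w^{-2}$. Moreover, on $\R$,
\begin{equation}\label{basic}
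F=(x-n^2)_++O(d^{-2}),\qquad n^2-x+3F\ge c\,n^2d\,(1+e^{2t}).
\end{equation}
\end{lemma}

\begin{proof}
For $y=\ell^{-1/2}f$, equation \eqref{prof} reads
\[
4(1-\ell\xi)^2\partial_\xi\bigl((1-\ell\xi)\partial_\xi y\bigr)=(y^2-\xi)y.
\]
Inserting $\sum\ell^ky_k$ gives equations for $L_+y_k$ whose right sides lie, by induction, in $\cS^{\min(k,3)-3/2}$. This defines the $y_k$.

The identity $f^2=w+(1-w)f''/(n^2f)$ determines a formal series $\sqrt w\,(1+\cdots)$ in $n^{-2}$. Its $j$-th coefficient is $\sqrt w$ times a polynomial in $1/w$ of degree at most $3j$. The identity $F=xw+f''/f$ then gives the $R_j$. By uniqueness of this formal solution, it agrees with \eqref{inner} expanded at $\xi=+\infty$.

Glue the two truncated series on $\frac56\le w\le\frac9{10}$ and call the result $\tilde f$. It solves \eqref{prof} with a uniformly negligible error, and it satisfies \eqref{basic}. By the second inequality in \eqref{basic}, $(1+e^{2t})^{-1}$ is a barrier for the linearization $-\partial_t^2+x(3\tilde f^2-w)$. The contraction principle gives an exact solution $\tilde f+g$ with $(1+e^{2t})g$ negligible. By the equation, $g'$ and $g''$ are negligible as well.

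This solution is positive for $t\ge0$. It is positive for $t<0$ by the maximum principle, since $n^2-x>0$ there. It tends to $0$ at $-\infty$ and to $1$ at $+\infty$. Hence it equals $f$.
\end{proof}

In formal constructions we replace $F$ by $x\tilde f^2$. This changes $V$ by a negligible amount.

\begin{lemma}\label{l:cx}
As a function of $t$, the profile extends holomorphically in $n$ to a sector $|\arg n|<c_0$, $|n|>C$. There $F=n^2(e^{2t}-1)_++O(d^{-2})$, with $d$ defined by means of $|n|$.
\end{lemma}

\begin{proof}
Fix a large real $n_0$, with corresponding $f_0,x_0,d$, and put $V_0=x_0(3f_0^2-w)$. For $n=n_0e^z$, the function $f_0+g$ solves \eqref{prof} if
\[
-g''+V_0g=(1-e^{2z})(f_0''+V_0g)-e^{2z}x_0(3f_0g^2+g^3).
\]
Let $\varpi=n_0^{-2}d^{-5/2}(1+e^{2t})^{-1}$. Lemma~\ref{l:prof} gives $|f_0''|\le CV_0\varpi$ and $x_0(f_0\varpi+\varpi^2)\le CV_0$.

In $\varpi$, replace $d$ by a smooth function comparable to $d+C_1\ell$, with $C_1$ large. The new weight $\tilde\varpi$ is comparable to $\varpi$ and satisfies $|\tilde\varpi''|\le V_0\tilde\varpi/2$, so it is a barrier. For $|z|$ below a fixed constant, contraction gives a solution that is holomorphic in $z$ and satisfies $|g|\le C|z|\varpi$. For real $z$ it is the profile, by the argument above. These local extensions therefore fit together. The estimate for $F$ follows from $x_0(f_0\varpi+\varpi^2)\le Cd^{-2}$.
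\end{proof}

\subsection{The scalar equation}
We look for solutions with $S=AD+BD'$. Put
\[
p=U-\nu A,\qquad q=-\nu B,\qquad A_*=A'+Bp,\qquad B_*=A+B'+Bq.
\]
Then $D''=pD+qD'$ and $S'=A_*D+B_*D'$. The equation for $S$ holds if
\begin{equation}\label{ric}
A_*'+B_*p=(U+2F)A-\nu,\qquad A_*+B_*'+B_*q=(U+2F)B.
\end{equation}
Give $n,m$ weight one, and give $x$, $F$ and the derivatives of $F$ weight two. Then \eqref{ric} has a formal solution $A=\sum_{j\ge0}A_j$, $B=\sum_{j\ge1}B_j$, where $A_j,B_j$ have weight $-2j$. Here $A_0=\nu/(F+\Lambda)$, and $B_1,A_1,B_2,\dots$ are found in turn, each by a division by $2\Lambda$. The function $v=D\exp(-\frac12\int q)$ formally solves
\begin{equation}\label{scalar}
v''=Pv,\qquad P=p+\tfrac14q^2-\tfrac12q'=\sum_{j\ge0}P_j,\qquad P_0=U+F-\Lambda.
\end{equation}

We say that $g$ is \emph{of type} $\phi$ on an interval if $|\partial_t^ig|\le C_i\phi\, d^{-i}$ there for all $i$.

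\begin{lemma}\label{l:red}
Let $J$ be an interval on which $U$ and $F$ are of type $\Lambda$, $U\ge-Cd^{-2}$, and $d^2\Lambda\ge n^c$. Then $A_j$, $B_j/d$ and $P_j/\Lambda$ are of type $(d^2\Lambda)^{-j}$, with $d$ smoothed.

Suppose that $|Y|\le1$ and that $HY$ is negligible. Then, at distance at least $cd$ from $\partial J$, the relations $S=AD+BD'$, $S'=A_*D+B_*D'$ and \eqref{scalar} hold up to negligible errors.
\end{lemma}

\begin{proof}
The types follow by induction from \eqref{ric}. In particular $q=O(1/d)$, so the factor $\exp(\frac12\int q)$ lies between $n^{-C}$ and $n^{C}$ on bounded intervals. In the one unbounded case used below, $q$ is integrable at $+\infty$.

Put $Z_1=S-AD-BD'$ and $Z_2=S'-A_*D-B_*D'$. Up to negligible errors,
\[
D''=pD+qD'-\nu Z_1,\qquad Z_1'=Z_2-qZ_1,\qquad Z_2'=(U+2F+\nu B_*)Z_1.
\]
The last coefficient, say $\lambda_+$, is of type $\Lambda$ and comparable to $\Lambda$. In the variables $\sqrt{\lambda_+}Z_1\pm Z_2$, the system is diagonal with rates $\pm\sqrt{\lambda_+}$, up to terms $O(1/d)$. Since $d\sqrt\Lambda\ge n^{c/2}$, it has an exponential dichotomy. Hence $Z_1$ and $Z_2$ are negligible away from $\partial J$.
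\end{proof}

We shall also use the following elementary fact. Here $\|\cdot\|$ is the supremum norm on the disc $|u-\frac32|<1$.

\begin{lemma}\label{l:sub}
Let $\mathcal F$ be the span of finitely many functions $u^\gamma(\log u)^l$. There are $c,C,\vartheta>0$ with the following property. Let $G=G_0+R$, where $0\ne G_0\in\mathcal F$, $R$ is holomorphic, and $\|R\|\le c\|G_0\|$. Then $\{u\in[1,2]:|G|\le\tau\|G_0\|\}$ is covered by $C$ intervals of length $C\tau^\vartheta$.
\end{lemma}

\begin{proof}
We have $\max_{[1,2]}|G|\ge c\|G\|$, because $\mathcal F$ has finite dimension. By Jensen's formula, $G$ has a bounded number of zeros $u_i$ in $|u-\frac32|<\frac34$. After dividing them out, Harnack's inequality gives $|G(u)|\ge c\|G_0\|\prod|u-u_i|$ on $[1,2]$.
\end{proof}

\section{The low Fourier modes}\label{s:low}

\begin{proposition}\label{p:low}
Fix $\eta\in(0,\frac13)$. There are $L,C$ such that the following holds for large $N$ and $2\le m\le N^{1/3-\eta}$. For all but at most $C$ integers $n\in[N,2N]$, there is no bounded $Y\ne0$ with
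\begin{equation}\label{almost}
\sup|HY|\le n^{-L}\sup|Y|.
\end{equation}
For fixed $m$, such a $Y$ exists for only finitely many $n$.
\end{proposition}

The small parameter is $\Omega=m^2\ell\le N^{-2\eta}$. We construct a solution from each side and compare the two at $w_1=\ell\,\Omega^{-1/3}$. We write $\cW(X,Y)=X\cdot Y'-X'\cdot Y$.

\subsection{The solution on the left}
Write $\ell^2H$ in the variable $\xi$. Note that $\ell=\Omega/m^2$ and $\ell^2\nu=2\Omega^{1/2}$. We seek $Y_-=(S_-,D_-)$ in the form
\begin{equation}\label{left}
D_-=\ell^{1/2}\sum_{k\ge0}\Omega^kD_k(\xi),\qquad S_-=(\ell\Omega)^{1/2}\sum_{k\ge0}\Omega^kS_k(\xi),\qquad D_0=y_0.
\end{equation}
The equations are $L_-D_k=2S_{k-1}+\cdots$ and $L_+S_k=2D_k+\cdots$. The dots involve only earlier terms of the same component.

By Lemma~\ref{l:prof}, the coefficients of $\ell^j$ in $\ell^2(n^2-x+F)$ and in $\ell^2F$ have orders at most $j-2$ and $j+1$ at $+\infty$. Induction gives
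\[
D_k\in\cS^{k+1/2},\qquad S_k\in\cS^{k-1/2},
\]
with polynomial dependence on $m^{-2}$. We normalize by $D_k(0)=m^{-2k}y_k(0)$. On $w\le w_1$, the error $HY_-$ is negligible, both uniformly and in $L^1(dt)$.

\subsection{The solution on the right}
Lemma~\ref{l:red} applies on $w\ge w_1/4$. Insert \eqref{outer} into \eqref{ric} and expand in $n^{-2}$. This gives
\begin{equation}\label{Pexp}
P=w^{-2}\sum_{j\ge0}(n^{-2}w^{-3})^j\,\Pi_j(w,m^2w).
\end{equation}
The $\Pi_j$ are polynomials of degree at most $j+1$ in the second variable, since every power of $m^2$ after the first comes with a factor $n^{-2}$. The functions $A$, $B$ and $q$ have expansions of the same kind. The leading term is
\[
P^{(0)}=m^2\Bigl(3-\frac2w\Bigr)+1-\frac1{w^2},
\]
which increases from $-\infty$ to $m^2$. Define $t_2$ by $P^{(0)}(t_2)=m^{4/3}$. Let $v_+$ be the bounded solution of the truncated equation $v''=Pv$ with $v_+(t_2)=1$.

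To obtain estimates uniform in $m$, treat $\varepsilon=n^{-2}$ as a complex variable with $|\varepsilon|\le cm^{-6}$. For $w\ge m^{-2}$ we then have $|P-P^{(0)}|\le Cc\,m^{-2}w^{-3}$. On $t\ge t_2$ we have $\operatorname{Re}P\ge m^{4/3}/2$. So $v_+$ is holomorphic in $\varepsilon$, with $|v_+|\le1$ and $|v_+'|\le Cm$ there.

For $t\le t_2$, put $\hat\kappa^2=\max\{-P^{(0)},m^{4/3}\}$ and $\mathcal E=\hat\kappa|v|^2+|v'|^2/\hat\kappa$. Then
\begin{equation}\label{energy}
|(\log\mathcal E)'|\le\frac{|\hat\kappa'|}{\hat\kappa}+\frac{|P+\hat\kappa^2|}{\hat\kappa}.
\end{equation}
Between $w=m^{-2}$ and $t=t_2$, the integral of the right side is at most $C\log m$. Indeed, $\hat\kappa\ge cm/\sqrt w$ for $w\le\frac12$, and the set where $|P^{(0)}|\le m^{4/3}$ has length $O(m^{-2/3})$. So the Cauchy data of $v_+$ at $w=m^{-2}$ have size between $m^{-C}$ and $m^C$. By Cauchy's estimates, they are power series in $\Omega^3=m^6\varepsilon$ with coefficients $O(m^C)$.

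On $w\le m^{-2}$ use the variable $z=m^2w$, so that $n^{-2}w^{-3}=\Omega^3z^{-3}$. The leading equation has a regular singular point at $z=0$, with exponents $\frac12,\frac12$. Its coefficients are otherwise holomorphic in $|z|<4$, uniformly in $m$. Solving order by order from $z=1$, we find
\begin{equation}\label{right}
v_+=z^{1/2}\sum_{j\ge0}(\Omega^3z^{-3})^jv_j(z)\qquad(\Omega^{2/3}/4\le z\le1),
\end{equation}
up to a negligible error. Each $v_j$ is a polynomial in $\log z$ whose coefficients are holomorphic and $O(m^C)$ in $|z|\le2$.

Define $D_+=v_+\exp(\frac12\int q)$, with the integral starting at $z=1$. Put $S_+=AD_++BD_+'$ and $Y_+=(S_+,D_+)$. At $w=w_1$ we have $\xi=\Omega^{-1/3}$ and $z=\Omega^{2/3}$. Hence \eqref{left} and \eqref{right} give, up to a negligible error,
\begin{equation}\label{Wser}
\cW_m:=\cW(Y_-,Y_+)\big|_{w=w_1}=\sum_{k\ge k_0}\Omega^{k/6}\omega_k(\log\Omega).
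\end{equation}
The $\omega_k$ are polynomials. Their degrees are bounded in terms of $k$. Their coefficients are independent of $n$ and are $O(m^C)$.

\begin{lemma}\label{l:wr}
If \eqref{almost} holds for some bounded $Y\neq0$, then $\cW_m$ is negligible, provided $L$ is large.
\end{lemma}

\begin{proof}
Let $\sup|Y|=1$. We have $Y=\sigma Y_+$ on $w\ge w_1/2$ for some constant $\sigma$, up to a negligible error. This follows from Lemma~\ref{l:red}, the maximum principle on $t\ge t_2$, estimate \eqref{energy}, and the bound $|P|\le Cw^{-2}$ for $z\le1$. Green's formula on $w\le w_1$ shows that $\cW(Y_-,Y)$ is negligible at $w_1$. So $\sigma\cW_m$ is negligible.

Suppose that $|\cW_m|\ge n^{-L'}$ for a fixed $L'$. Then $Y$ is negligible on $w\ge w_1/2$. It is also negligible on $w\le-w_1/2$, because $V\ge cn^2d$ on $w\le-w_1/4$.

It remains to consider functions supported in $|w|\le w_1$. For these, since $f$ is increasing,
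\[
\int D'^2+\frac{f''}fD^2=\int f^2\bigl|(D/f)'\bigr|^2\ge cw_1^{-2}\int D^2=c\,\Omega^{2/3}\ell^{-2}\int D^2.
\]
Also $U+2F\ge c\ell^{-2}$, while $\nu=2\Omega^{1/2}\ell^{-2}$. Hence $H\ge1$ on such functions. Applying this to a cutoff of $Y$ shows that $Y$ is negligible everywhere, a contradiction.
\end{proof}

\subsection{The first nonzero coefficient}

\begin{lemma}\label{l:coef}
One of the polynomials $\omega_0,\omega_{18}$ is a constant of modulus at least $cm^{-C}$.
\end{lemma}

\begin{proof}
The coefficients can be identified by fixing $m$ and letting $n\to\infty$. The Wronskian may then be evaluated at $w=\ell^{1/2}$, since both expansions remain valid there.

Put $\lambda=m^2$, $g=e^{2t}-1$ and $\chi=\sqrt{1+3m^2}$. The leading term of $v_+$ is $\sqrt w\,\delta$, where
\begin{equation}\label{hyd}
\delta''+\frac2g\delta'=\lambda\Bigl(1-\frac2g\Bigr)\delta.
\end{equation}
Thus $\delta$ is a multiple of
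\[
e^{-mt}\,{}_2F_1\bigl(\tfrac{m+1-\chi}2,\tfrac{m+1+\chi}2;m+1;e^{-2t}\bigr).
\]

\emph{Case 1: $\chi\notin\Z$.} As $t\to0$ we have $\delta=\sigma_0(\log w+\sigma_1)+o(1)$, where
\[
\sigma_1=\tfrac{\Gamma'}\Gamma\bigl(\tfrac{m+1-\chi}2\bigr)+\tfrac{\Gamma'}\Gamma\bigl(\tfrac{m+1+\chi}2\bigr)-2\Gamma'(1).
\]
Since $\chi^2\in\Z$, we have $\operatorname{dist}(\chi,\Z)\ge1/(2\chi+1)$, and so $|\sigma_1|\le Cm$. The lower bound on the Cauchy data at $z=1$ now gives $|\sigma_0|\ge cm^{-C}$. By \eqref{left} and \eqref{right}, $\cW_m\to\lim_{t\to0}w\delta'=2\sigma_0$. Hence $\omega_0=2\sigma_0$.

\emph{Case 2: $\chi\in\Z$.} Then $\chi=m+1+2j$ for an integer $j\ge0$. So $\delta$ is a multiple of $e^{-mt}P_j^{(m,0)}(1-2e^{-2t})$, with $P_j^{(m,0)}$ a Jacobi polynomial. As before, $|\delta(0)|\ge cm^{-C}$. We divide $Y_+$ by $\delta(0)$. The norm of the Jacobi polynomial then gives
\begin{equation}\label{jac}
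\delta(0)=1,\qquad\int_0^\infty e^{-2t}\delta^2\,dt=\frac1{2\chi}.
\end{equation}
It suffices to prove that, with this normalization,
\begin{equation}\label{pell}
\cW_m=\frac{\gamma}{n^2}\Bigl(\frac12-\frac1\chi\Bigr)+o(n^{-2}),\qquad\gamma=\lambda(\lambda-1).
\end{equation}
Indeed $\chi\ge7$ and $n^{-2}=\Omega^3/m^6$.

Put $\psi=(\lambda\delta-\delta'')/2$. Equation \eqref{hyd} gives
\begin{equation}\label{sys}
\delta'=g\psi-\lambda\delta,\qquad g\psi'=\bigl((\lambda-2)g-4\bigr)\psi-\gamma\delta.
\end{equation}
In particular $\psi_0:=\psi(0)=-\gamma/4$ and $\psi'(0)=-(\lambda+2)\psi_0/3$. Define
\[
Y_*=(S_*,D_*)=\Bigl(\frac{f\psi-f'\delta'}{nm},\ f\delta\Bigr).
\]
Differentiating \eqref{prof} gives $f'''=(n^2-x+3F)f'-2(x-F)f$. Using this and $F=n^2g+f''/f$, we find
\[
HY_*=(R,0),\qquad nmR=-2(1-g)\psi f''-4\psi'f'+(\lambda\psi-\psi'')f.
\]
Let $e_\pm=Y_\pm-Y_*$. Let $e^S$ be the first component of $e_-$ for $w<\ell^{1/2}$, and of $e_+$ for $w>\ell^{1/2}$. Green's formula on the two half-lines gives, up to a negligible error,
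\begin{equation}\label{green}
\cW_m=-\int S_*R\,dt-\int e^SR\,dt+\cW(e_-,e_+).
\end{equation}

We first treat the last two terms. Inessential powers of $\log n$ are omitted from the $O$-terms.

The function $Y_*$ has an expansion of the form \eqref{left}, and $R$ first enters the recursion in the equation for $S_1$. So $Y_*$ and $Y_-$ have the same $D_0,S_0,D_1$. Since $L_+(y_0-2\xi\partial_\xi y_0)=24\,\partial_\xi^2y_0$, we obtain
\[
e_-=\Bigl(\frac{\psi_0\ell^{1/2}}{3nm}(y_0-2\xi\partial_\xi y_0)+O(n^{-1}d^{3/2}),\ O(d^{5/2})\Bigr),
\]
with rapid decay as $\xi\to-\infty$.

On the right, $Y_*$ and $Y_+$ have the same leading terms. The term of order $n^{-2}$ in the second component of $e_+$ solves $-v''+P^{(0)}v=O(n^{-2}w^{-5/2})$. Together with \eqref{right}, this gives
\[
e_+=\bigl(O(n^{-3}w^{-7/2}),\ O(n^{-2}w^{-1/2})\bigr)\qquad(w\ge\ell^{1/2}).
\]
A derivative costs a factor $1/d$. Also $R=O(n^{-1}d^{-3/2})$, with exponential decay at infinity. It follows that $\cW(e_-,e_+)=o(n^{-2})$ and
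\begin{equation}\label{second}
\begin{split}
n^2\lambda\int e^SR\,dt&\to-\frac43\psi_0^2\int_\R\partial_\xi^2y_0\,(y_0-2\xi\partial_\xi y_0)\,d\xi\\
&=-\frac43\psi_0^2\Bigl[y_0\partial_\xi y_0-\xi(\partial_\xi y_0)^2\Bigr]_{-\infty}^{\infty}=-\frac{\psi_0^2}3 .
\end{split}
\end{equation}

For the first term of \eqref{green}, regard $I[f]=n^2\lambda S_*R$ as a quadratic expression in $f$. Then $I[f]=G_1f'^2+G_2f^2+T[f]'$, where
\begin{align*}
G_1&=-\bigl((1-g)\delta'\psi\bigr)'+4\delta'\psi'+2(1-g)\psi^2,\\
T[f]&=(1-g)\delta'\psi f'^2-2(1-g)\psi^2ff'+G_3f^2,
\end{align*}
and $G_2,G_3$ are smooth and independent of $n$. We have $G_1(0)=\psi_0(4\psi_0+\gamma)=0$, and $f'^2\le C/d$. By dominated convergence,
\[
\int I[f]\,dt\to\int_0^\infty\bigl(I[\sqrt w]-T[\sqrt w]'\bigr)\,dt.
\]
By \eqref{sys},
\[
I[\sqrt w]=\lambda e^{-2t}\delta\Bigl[\Bigl(4\lambda-8+\frac{4\lambda-14}g-\frac6{g^2}\Bigr)\psi-\gamma\Bigl(\frac4g+\frac2{g^2}\Bigr)\delta\Bigr].
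\]
This equals $2\lambda\gamma e^{-2t}\delta^2+(\lambda e^{-2t}\Xi)'$, where
\begin{multline*}
\Xi=\gamma\Bigl(\frac1{2g}-\frac{\lambda-4}6+\frac{\lambda-1}3g\Bigr)\delta^2+\Bigl(\frac1g+2-\lambda+\frac\gamma3g(1-2g)\Bigr)\delta\psi\\
+\frac g6\bigl(1-(\lambda-2)g+2(\lambda-1)g^2\bigr)\psi^2 .
\end{multline*}
To check this, use \eqref{sys} and $g'=2(1+g)$, and compare the coefficients of $\delta^2$, $\delta\psi$ and $\psi^2$. As $t\downarrow0$,
\begin{align*}
T[\sqrt w]-\lambda e^{-2t}\Xi&=-\frac\lambda2\,\frac{\gamma\delta+4\psi}g+\lambda(\lambda-1)\psi_0-\psi_0^2+\frac{\lambda\gamma(\lambda-4)}6+o(1)\\
&\to2\lambda\psi_0+\frac{\psi_0^2}3,
\end{align*}
because $(\gamma\delta+4\psi)/g=(\lambda-2)\psi-\psi'\to\frac43(\lambda-1)\psi_0$. With \eqref{jac}, we get
\[
\int I[f]\,dt\to\frac{\lambda\gamma}\chi-\frac{\lambda\gamma}2+\frac{\psi_0^2}3.
\]
Combining this with \eqref{green} and \eqref{second} proves \eqref{pell}.
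\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:low}]
For fixed $m$, the proof of Lemma~\ref{l:coef} shows that $|\cW_m|\ge c_mn^{-2}$ for large $n$. Lemma~\ref{l:wr} then gives the last assertion.

In general, regard the truncated series \eqref{Wser} as a function $G$ of $u=n/N$. Let $G_0$ be the sum of its terms with $k\le K_1$, where $K_1\ge18$. Lemma~\ref{l:coef} gives $\|G_0\|\ge cN^{-C}$. For a suitable $K_1=K_1(\eta)$, the remaining terms are $O(N^{-C-1})$. By Lemma~\ref{l:sub}, if $L'$ is large, then $|G|\le N^{-L'}$ at only boundedly many integers $n$. Now apply Lemma~\ref{l:wr}.
\end{proof}

\section{The two transition ranges}\label{s:tr}

Near $m=n^{1/3}$ and $2n-m=n^{1/3}$ we use no asymptotic expansion. Instead we transport information from larger values of $n$. We first need a positivity statement.

\begin{lemma}\label{l:pos}
Fix $\eta>0$. If $m=2n-M$ with $1\le M\le n^{1/3-\eta}$, and $n$ is large, then $H\ge cn^{4/3}$.
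\end{lemma}

\begin{proof}
Let $Q_0$ be the quadratic form of $-\partial_t^2+f''/f$, which is nonnegative. In the variables $a,b$, the form of $H$ is twice
\[
Q_0[a]+Q_0[b]+\int-mMa^2+m(m+2n)b^2+F(a+b)^2.
\]
Put $F_1=\min\{F,n^2\}$. The integrand is at least $(F_1/3-2nM)(a^2+b^2)$. Also
\[
Q_0[a]\ge\frac16Q_0[a]\ge\frac16\int\frac{f''}fa^2,
\]
and likewise for $b$. Finally, \eqref{basic} gives $f''/f+2F_1\ge cn^{4/3}$.
\end{proof}

\begin{proposition}\label{p:tr}
Assertions {\rm(1)} and {\rm(2)} of Theorem~\ref{t:block} hold if $\eta$ is small enough.
\end{proposition}

\begin{proof}
In (1) we may assume $m\ge N^{1/3-\eta}$, by Proposition~\ref{p:low}. Put $N_1=N^{1+7\eta}$, so that $N^{1/3+\eta}\le N_1^{1/3-\eta}$. Keep $m$ fixed in case (1), and $M$ fixed in case (2). By Lemma~\ref{l:cx}, $H$ depends holomorphically on $n$ in
\[
N/4<|n|<8N_1,\qquad|\arg n|<c_0,
\]
where we take $c_0$ small. The form domain $\{Y\in H^1(\R):e^tS\in L^2\}$ does not depend on $n$. Let
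\[
W=\frac{N^{1.1}}{|t|+1/N}\,\mathbf 1_{\{|t|\le3\}}.
\]
We claim that
\begin{equation}\label{coer}
\operatorname{Re}\langle(H+W)Y,Y\rangle\ge c\int|Y'|^2+(W+1)|Y|^2+e^{2t}|S|^2.
\end{equation}
On $|t|\le3$, the errors $O(d^{-2})$ of Lemma~\ref{l:cx} are $o(W)$. For $|t|>3$ they are bounded.

In case (1) and for $|t|\le3$, the remaining part of $\operatorname{Re}V$ has diagonal entries at least $c|n|^2|t|$ and $0$. The coupling therefore costs at most $Cm^2|D|^2/|t|$ for $|t|\ge1/N$, and at most $|\nu||Y|^2$ for $|t|\le1/N$. Both coefficients are $o(W)$. For $t\ge3$ we have $U=m^2+O(1)$ and $|\nu|^2/\operatorname{Re}F\le m^2/10$. For $t\le-3$ we have $\operatorname{Re}V\ge c|n|^2$.

In case (2), put $\phi=(e^{2t}-1)_+$. In the variables $a,b$,
\[
V=n^2\begin{pmatrix}1-e^{2t}+2\phi&\phi\\\phi&9-e^{2t}+2\phi\end{pmatrix}+O(|n|M+d^{-2}).
\]
The displayed matrix is at least $c\min\{|t|,1\}$, and it controls $e^{2t}|a+b|^2$ for large $t$. This absorbs the error $|n|M$ when $|t|\ge CM/|n|$. For smaller $|t|$, that error is $o(W)$. This proves \eqref{coer}.

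Consequently $\mathcal K(n)=W^{1/2}(H+W)^{-1}W^{1/2}$ is holomorphic in $n$. Its trace norm is at most
\[
C\operatorname{Tr}W^{1/2}(-\partial_t^2+W+1)^{-1}W^{1/2}\le CN^{0.55}.
\]
For the last bound, cut $[-3,3]$ into $O(N^{0.55})$ intervals of length comparable to $W^{-1/2}$ and use Neumann bracketing. Each interval contributes $O(1)$.

The determinant $\mathcal D(n)=\det(1-\mathcal K(n))$ thus satisfies $\log|\mathcal D|\le CN^{0.55}$. It vanishes at every degenerate $n$. Indeed, $V$ is uniformly positive for $|t|>3$, so a bounded solution lies in the form domain.

For real $n$, the operator $\mathcal K(n)$ is nonnegative. An eigenvalue $\tau>0$ corresponds to a solution of $HY=(\tau^{-1}-1)WY$. Apply Proposition~\ref{p:low} or Lemma~\ref{l:pos} at the scale $N_1$. We get $n_1\in[N_1,2N_1]$ for which every eigenvalue satisfies $|1-\tau|\ge N^{-C}$. At most $CN^{0.55}$ eigenvalues exceed $\frac12$, so
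\[
\log|\mathcal D(n_1)|\ge-CN^{0.55}\log N.
\]

Finally, apply the Poisson--Jensen formula in the rectangle covered by $\log n$. Its Green function with pole at $\log n_1$ is at least $cN^{-C_0\eta}$ on $[\log N,\log2N]$, where $C_0$ depends only on $c_0$. So $\mathcal D$ has at most $CN^{0.55+C_0\eta}\log N$ zeros in $[N,2N]$. For small $\eta$ and large $N$, this is less than $N^{3/5}$.
\end{proof}

From now on $\eta$ is fixed.

\section{A quantization rule for the intermediate modes}\label{s:wkb}

Put
\[
\alpha=\frac mn,\qquad\rho=\alpha(2-\alpha),\qquad h=(\ell/\rho)^{1/2}.
\]
In the range (3) of Theorem~\ref{t:block} we have $h\le Cn^{-\eta/2}$. Note that $n\rho^{3/2}=h^{-3}$.

A function is \emph{constructible} if it is a polynomial in globally subanalytic functions and logarithms of such functions. Parameter integrals of globally subanalytic functions are constructible \cite{CM,CLR}. Near either endpoint, a constructible function on $(0,2)$ is a polynomial in $\log\rho$ whose coefficients are convergent Puiseux series in $\rho$.

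\begin{proposition}\label{p:wkb}
There are real analytic constructible functions $a_k,b_k$ on $(0,2)$, with $|a_k|+|b_k|\le C_k\rho^{-1-k/2}$, for which the following holds. Let
\[
\Phi_K(n,m)=\sum_{k=0}^Kn^{1-k/3}\bigl(a_k(\alpha)+b_k(\alpha)\log n\bigr).
\]
Suppose that $h\le Cn^{-\eta/2}$ and that $K$ is large. Then $|\Phi_K|\le Cn$. If $(n,m)$ is degenerate, then $\operatorname{dist}(\Phi_K(n,m),\Z)$ is negligible. Moreover $a_0$ is not affine, $b_k=0$ for $k<6$, and
\begin{equation}\label{b6}
b_6(\alpha)=\frac{\alpha+4\rho}{12\pi\rho^{3/2}}>0.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the oscillatory region.} Put
\[
w_1=h\rho,\qquad w_*=\frac{4-\alpha^2}{6-\alpha^2},\qquad J=\{-2w_1\le w\le\tfrac54w_*\}.
\]
On $J$ we have $\Lambda\asymp n^2(\alpha+t_+)$ and $d\le C(\alpha+t_+)$. So Lemma~\ref{l:red} applies, with $d^2\Lambda\ge ch^{-2}$. We have
\begin{equation}\label{P0}
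P_0=\frac{2m^2(F-F_*)}{\Lambda+F+m^2}+(n^2-x+F),\qquad F_*=2n^2-\frac{m^2}2,
\end{equation}
and $x-n^2=F_*$ exactly at $w=w_*$.

On the part of $J$ where $w\le w_*/2$, put $\kappa_0=\sqrt{-P_0}$. By \eqref{P0} and Lemma~\ref{l:prof}, $P_0$ is of type $\kappa_0^2$, and
\[
\kappa_0^2\asymp\frac{n^2\rho\,\alpha}{\alpha+t_+},\qquad d\kappa_0\ge\frac ch.
\]
The equation $\kappa^2=-P+\kappa^{1/2}(\kappa^{-1/2})''$ has a formal solution $\kappa=\sum\kappa_j$. Here $\kappa_j$ has weight $1-2j$ and is of type $\kappa_0(d\kappa_0)^{-2j}$. The functions $\kappa^{-1/2}e^{\pm i\int\kappa}$ solve \eqref{scalar} up to negligible errors. Let $t_-$ and $t_+^*$ be the points where $w=-w_1$ and $w=w_*/2$.

Now let $HY=0$ and $\sup|Y|=1$.

\emph{Step 2: the core.} For $w\le-w_1/2$, the function $f$ is negligible. The potential in the equation for $b$ is at least $2nm$ there, so $b$ is negligible for $t\le t_-$.

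The function $a$ solves Bessel's equation of order $k=n-m$, with an error that is $e^{2t}$ times a negligible quantity. The Green function of this equation is bounded by $n^C(1+|t|)$. Hence, up to a negligible error, $a$ is a constant multiple of $J_k(r)$ on $t\le t_-$.

Debye's expansion \cite[Chapter 10]{Olver} is the Liouville--Green approximation for $F=0$, normalized at $r=\infty$. Its parameter is $x^2/(x-k^2)^3\le Ch^6$ on $t\ge t_-$. It shows that near $t_-$ the function $v$ is a multiple of $\kappa^{-1/2}\cos(\theta_-+\int_{t_-}^t\kappa)$, where
\begin{equation}\label{debye}
\theta_-=\sqrt{x-k^2}-k\arccos\frac kr-\frac\pi4+\sum_{j\ge1}(x-k^2)^{\frac12-j}\,Q_j\Bigl(\frac{k^2}{x-k^2}\Bigr).
\end{equation}
The right side is evaluated at $t_-$, and $Q_j$ is a polynomial of degree at most $j$. The formula is valid for both signs of the integer $k$, since $J_{-k}=(-1)^kJ_k$.

\emph{Step 3: the outer turning point.} Put $w=w_*z$ with $\frac12\le z\le\frac54$, and let
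\[
\mu=n\alpha(2-\alpha)^{3/2}=h^{-3}\alpha^{-1/2}.
\]
By \eqref{outer} and \eqref{P0}, a Liouville transformation turns \eqref{scalar} into
\[
\partial_z^2\tilde v=\mu^2\sum_{j\ge0}\mu^{-2j}q_j(z,\alpha)\,\tilde v,\qquad\frac{q_0}{z-1}>0.
\]
The $q_j$ are analytic on the closed rectangle $[\frac12,\frac54]\times[0,2]$. Indeed, $\Lambda/n^2$ is bounded below there, and the coefficient of $n^{2-2j}$ in $P$ has a pole of order at most $3j-1$ at $w=0$.

Let $\{\zeta,z\}$ denote the Schwarzian derivative. The equation
\[
\zeta\zeta_z^2-\tfrac12\mu^{-2}\{\zeta,z\}=\sum\mu^{-2j}q_j
\]
has a formal solution $\zeta=\sum\mu^{-2j}\zeta_j$ with coefficients analytic on the same rectangle. The function $\zeta_0$ is the Langer variable. Each later $\zeta_j$ is the regular solution of an equation $2\zeta_0\partial_z\zeta_0\,\partial_z\zeta_j+(\partial_z\zeta_0)^2\zeta_j=\cdots$.

By \eqref{P0}, $V\ge c\mu^2/w_*^2$ for $w\ge\frac98w_*$. So $Y$ is negligible for $w\ge\frac76w_*$. By variation of constants, $\tilde v$ is a multiple of $\zeta_z^{-1/2}\mathrm{Ai}(\mu^{2/3}\zeta)$ on $\frac12\le z\le\frac65$, up to a negligible error. The expansion of the Airy function shows that near $t_+^*$ the function $v$ is a multiple of $\kappa^{-1/2}\sin(\theta_++\int_t^{t_+^*}\kappa)$, where
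\begin{equation}\label{airy}
\theta_+=\frac\pi4+\sum_{j\ge0}\mu^{1-2j}\vartheta_j(\alpha)
\end{equation}
and the $\vartheta_j$ are analytic on $[0,2]$.

Define
\begin{equation}\label{phase}
\pi\Phi=\theta_-+\int_{t_-}^{t_+^*}\kappa\,dt+\theta_+-\frac\pi2.
\end{equation}
The Wronskian of the two oscillatory solutions above is $\pm\sin\pi\Phi$. Suppose its modulus is at least $n^{-L'}$ for a fixed $L'$. Then both multiples are negligible, so $Y$ is negligible on all of $\R$, which is impossible. Hence $\operatorname{dist}(\Phi,\Z)$ is negligible. Also $|\Phi|\le Cn$.

\emph{Step 4: expansion of the phase.} We show that each term of \eqref{phase} has an expansion
\begin{equation}\label{hexp}
\sum_{k\ge0}h^{k-3}\bigl(\tilde a_k(\alpha)+\tilde b_k(\alpha)\log h\bigr),
\end{equation}
with analytic constructible coefficients of size $O(\rho^{-3/2})$. Since $h=n^{-1/3}\rho^{-1/2}$, this gives the stated form of $\Phi_K$.

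For $\theta_+$, the claim is \eqref{airy}. For $\theta_-$, it follows from \eqref{debye} by Taylor expansion in $h$, because $x-k^2=n^2\rho(1+O(h))$. We split the integral at $w=w_1$.

On $|w|\le w_1$, use the variables $\tilde w=w/\rho$ and $\tilde F=F/(n^2\rho)$. Then
\[
\kappa_j\,dt=h^{6j-3}G_j(\alpha;\tilde w,\tilde F,\partial_{\tilde w}\tilde F,\dots)\,d\tilde w.
\]
Here $G_j$ is a polynomial in the derivatives of $\tilde F$, of total differential order at most $2j$. Its coefficients are algebraic. They are holomorphic and bounded for $|\tilde w|,|\tilde F|\le c$, uniformly in $\alpha$. Indeed, on this set $\Lambda\asymp n^2\alpha$ and $\kappa_0^2=n^2\rho(1+O(c))$.

By \eqref{inner},
\[
\tilde w=h^2\xi,\qquad\tilde F=h^2\sum_{i\ge0}(h^2\rho)^iF_i(\xi),
\]
where $F_i\in\cS^{i+1}$ has no logarithms. Expand $G_j$ in its Taylor series and integrate over $|\xi|\le1/h$. Each integral in $\xi$ has an expansion in integer powers of $h$, plus a multiple of $\log h$ that comes from the term $1/\xi$ at $+\infty$. Each Taylor order and each increase of $i$ or $j$ gains a positive power of $h$. This gives \eqref{hexp}.

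On $w_1\le w\le w_*/2$, insert \eqref{outer}. We get
\[
\kappa=\sum_{j\ge0}n^{1-2j}\kappa^{(j)}(w,\alpha),\qquad|n^{1-2j}\kappa^{(j)}|\le C_j\,n\,\bigl(n^2\min\{w,\rho\}^3\bigr)^{-j},
\]
with $\kappa^{(j)}$ analytic and semialgebraic. The integral of the $j$-th term over $c\rho\le w\le w_*/2$ is $h^{6j-3}$ times an admissible coefficient.

In $|w|\le c\rho$, the function $\kappa^{(j)}$ is meromorphic. Its only pole is at $w=0$, and has order at most $\max\{3j-1,0\}$. We integrate its principal part explicitly over $h\rho\le w\le c\rho$. We integrate its regular part from $0$ to $c\rho$ and subtract the Taylor series of the integral from $0$ to $h\rho$. This again gives \eqref{hexp}.

\emph{Step 5: the logarithm.} Let $r_j$ be the residue of $\kappa^{(j)}dt$ at $w=0$. The outer integral contributes $-n^{1-2j}r_j\log h$. The terms $1/\xi$ of the inner integrand reassemble into the same residues, because \eqref{outer} is the expansion of \eqref{inner} at $+\infty$. So the inner integral contributes the same amount. Since $r_0=0$, we get $b_k=0$ for $k<6$ and $\pi b_6=\frac23r_1$.

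The only singular part of $n^{-1}\kappa^{(1)}$ is $R_0\,\partial_F\kappa_0$, evaluated along $F=x-n^2$. We have
\[
R_0=-\frac1{4t^2}-\frac1{2t}+O(1),\qquad\partial_F\kappa_0=\frac{F/\Lambda-2}{2\kappa_0}.
\]
At $t=0$ we have $\kappa_0^2=n^2\rho$, $F'=2n^2$ and $(\kappa_0^2)'=-2n^2$. Hence
\[
n\,\partial_F\kappa_0=-\rho^{-1/2}-\tfrac12\alpha\rho^{-3/2}t+O(t^2).
\]
Thus $r_1=(\alpha+4\rho)/(8\rho^{3/2})$, which proves \eqref{b6}.

Finally,
\[
\pi a_0=\sqrt\rho-(1-\alpha)\arccos(1-\alpha)+\int_{0<w<w_*}\kappa^{(0)}\,dt.
\]
As $\alpha\to2$, this gives $a_0-(\alpha-1)\asymp(2-\alpha)^{3/2}$. So $a_0$ is not affine.
\end{proof}

\section{Integer points and nondegeneracy}\label{s:count}

Here ``definable'' refers to the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{vdDM}, in which $\Phi_K$ is definable. We use three known facts.
\begin{itemize}
\item The fibres of a definable family have a bounded number of connected components.
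\item Given $s$, each fibre of dimension $k$ of a bounded definable family is covered by a bounded number of maps from $(0,1)^k$ with $C^s$ norm at most a constant \cite{PW}.
\item An irreducible plane curve of degree $e\ge2$ contains $O(T^{1/e+\epsilon})$ integer points in a square of side $T$, uniformly in its coefficients \cite{BP}.
\end{itemize}

\begin{lemma}\label{l:det}
Let $k\in\{1,2\}$ and $\epsilon>0$. There are $e$ and $L_0$, depending only on $\epsilon$, with the following property. Let $X\subset[-1,1]^{k+1}$ run through a definable family of sets of dimension at most $k$. Then the integer points within distance $T^{-L_0}$ of $TX$ lie on $O(T^\epsilon)$ algebraic hypersurfaces of degree at most $e$.

If $k=1$, all but $O(T^{1/2+2\epsilon})$ of these points lie on $O(T^\epsilon)$ straight lines.
\end{lemma}

\begin{proof}
Let $E\asymp e^{k+1}$ be the number of monomials of degree at most $e$ in $k+1$ variables. Parametrize $X$ with $s$ large, and divide $(0,1)^k$ into cubes of side $T^{-\epsilon/k}$. Take $E$ integer points near the image of one cube, and evaluate the $E$ monomials at them.

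Let $B_E\ge cE^{1+1/k}$ be the sum of the $E$ smallest degrees of monomials in $k$ variables. Taylor expansion bounds the determinant of these values by
\[
CT^{eE}\bigl(T^{-\epsilon B_E/k}+T^{-L_0}\bigr).
\]
Since $E^{1/k}/e\to\infty$, this is less than one when $e$, $L_0$ and $T$ are large. The determinant is an integer, so it vanishes. Hence the integer points near the image of each cube lie on one hypersurface.

For $k=1$, decompose these curves into irreducible components and apply \cite{BP}.
\end{proof}

Let $\mathcal R_N$ be the set of real pairs $(n,m)$ with $N\le n\le2N$ and $\rho\ge\frac12N^{-2/3+\eta}$. On this set, the $k$-th term of $\Phi_K$ is $O(N^{3-k\eta/2})$. The next two lemmas express that the graph of $\Phi_K$ is far from algebraic surfaces and from lines. In both, $L$ does not depend on $K$, and $N$ is large in terms of $K$.

\begin{lemma}\label{l:area}
Given $e$ and $L_1$, there is $L$ such that the following holds for all large $K$. If $G$ is a real polynomial of degree at most $e$ whose largest coefficient has modulus one, then
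\[
\mathcal Z_G=\bigl\{(n,m)\in\mathcal R_N:|G(n,m,\Phi_K(n,m))|\le N^{-L}\bigr\}
\]
has area at most $N^{-L_1}$.
\end{lemma}

\begin{proof}
Put $G_\alpha(u,j)=G(Nu,\alpha Nu,j)$. Its coefficients are polynomials in $\alpha$. Outside a set of $\alpha$ of measure $N^{-L_1-3}$, one of them has modulus at least $N^{-C}$. Fix such an $\alpha$.

Choose $K_1\ge6$ so that the terms of $\Phi_K$ with $k>K_1$ are $O(N^{-2})$. Then
\[
\Phi_K(Nu,\alpha Nu)=\phi_1(u)+\tau\bigl(\phi_2(u)\log u+R(u)\bigr).
\]
Here $\phi_1,\phi_2$ lie in the span of the functions $u^{1-k/3}$, $k\le K_1$, and $\|\phi_2\|=1$. By \eqref{b6} we have $\tau\ge c/N$, and hence $\|R\|\le C/N$.

Let $\tilde G(u,y)=G_\alpha(u,\phi_1(u)+\tau y)$. It lies in a fixed finite-dimensional space of polynomials in $u^{\pm1/3}$ and $y$. Inverting the substitution shows that its norm is at least $N^{-C}$.

The function $\log u$ is transcendental over $\R(u^{1/3})$. So $G_0=\tilde G(u,\phi_2\log u)$ is not identically zero. By compactness, $\|G_0\|$ is at least a constant times the norm of $\tilde G$. Including $R$ changes $G_0$ by $O(\|G_0\|/N)$.

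Lemma~\ref{l:sub} now shows that, for large $L$, the corresponding set of $u$ has measure at most $N^{-L_1-3}$. Integration in $\alpha$ completes the proof.
\end{proof}

\begin{lemma}\label{l:line}
There are $c_1\in(0,\frac1{10})$ and $L$ such that the following holds for all large $K$. Given a line $m=\sigma n+\beta$ and an affine function $l(n)$, at most $CN^{1-c_1}$ integer points of $\mathcal R_N$ on the line satisfy $|\Phi_K(n,m)-l(n)|\le N^{-L}$.
\end{lemma}

\begin{proof}
We distinguish three cases.

\emph{Points with $\min\{\alpha,2-\alpha\}\le N^{-2c_1}$.} Let $M$ denote $m$ or $2n-m$, whichever is small, so that $M\le2N^{1-2c_1}$. If $M$ is not constant on the line, distinct integer points have distinct values of $M$, and we are done.

Suppose that $M$ is constant. Then $M\ge N^{1/3}$. Expand $a_k$ and $b_k$ at the relevant endpoint. Up to $O(N^{-L})$, the function $\Phi_K$ becomes a finite sum of monomials
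\[
n^\gamma M^{1-k/3-\gamma}(\log n)^i(\log M)^{i'}.
\]
Only boundedly many of them exceed any given negative power of $N$.

By \eqref{b6}, $b_6$ is asymptotic to a multiple of $\alpha^{-1/2}$ at $0$, and of $(2-\alpha)^{-3/2}$ at $2$. So a monomial with $k=6$ occurs, with $\gamma=-\frac12$ or $\gamma=\frac12$ respectively. For this $\gamma$ and some $i$, the coefficient of $n^\gamma(\log n)^i$ is a nontrivial sum of terms $M^{\gamma'}(\log M)^{i'}$. Its leading term dominates, because $M\ge N^{1/3}$. So this coefficient is at least $N^{-C}$ in modulus.

The function $l$ cannot cancel it. Lemma~\ref{l:sub}, applied in the variable $u=n/N$, leaves only boundedly many integers $n$ when $L$ is large.

\emph{The other points, when $|\beta|\le N^{1-3c_1}$.} Here $\alpha=\sigma+\beta/n$ and $|\beta|/n\le CN^{-c_1}\rho$. The endpoint expansions give
\[
|\partial_\alpha^ia_k|+|\partial_\alpha^ib_k|\le C_{k,i}\,\rho^{-2-k/2-i}.
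\]
So we may expand $\Phi_K$ in powers of $\beta/n$ about $\alpha=\sigma$, gaining a power of $N$ at each order. Since $b_k=0$ for $k<6$, the coefficient of $n^{-1}\log n$ is exactly $b_6(\sigma)\ge c$. Lemma~\ref{l:sub} again leaves boundedly many $n$.

\emph{The other points, when $|\beta|>N^{1-3c_1}$.} Consider the real $n$ in this range for which $|\Phi_K-l|\le1$. By definability they form a bounded number of intervals. Suppose that one of these has length at least $N^{1-c_1}$.

On it, $\alpha$ runs through an interval of length at least $N^{-4c_1}/4$. The quotient $l(n)/n$ is an affine function of $\alpha$, and it differs from $a_0(\alpha)$ by $O(N^{-1/3+3c_1})$.

On the other hand, $\partial_\alpha^2a_0$ is analytic, not identically zero, and has power-logarithmic asymptotics at both endpoints. So on every interval of small length $\tau$, the distance from $a_0$ to the affine functions is at least $\tau^{C_2}$, for a fixed $C_2$. This is a contradiction if $(4C_2+3)c_1<\frac13$.
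\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:block}]
The first assertion of Theorem~\ref{t:block} is contained in Proposition~\ref{p:low}. Assertions (1) and (2) are Proposition~\ref{p:tr}. We prove (3).

Take $\epsilon=c_1/6$, and let $e,L_0$ be as in Lemma~\ref{l:det}, for both values of $k$. Put $L_1=2L_0+2$. Choose $L\ge L_0+1$ as in Lemmas~\ref{l:area} and~\ref{l:line}. By Proposition~\ref{p:wkb}, we can fix $K$ so that every degenerate pair in $\mathcal R_N$ satisfies
\[
|\Phi_K(n,m)-j|\le N^{-L-e-1}\qquad\text{for some }j\in\Z.
\]

Apply Lemma~\ref{l:det} to the graph of $\Phi_K$, with $T=CN$. The triples $(n,m,j)$ lie on $O(N^\epsilon)$ surfaces $G=0$ of degree at most $e$. So the pairs $(n,m)$ lie in $O(N^\epsilon)$ sets $\mathcal Z_G$.

By Lemma~\ref{l:area}, every point of $\mathcal Z_G$ is within distance $N^{-L_0-1}$ of $\partial\mathcal Z_G$. These boundaries form a definable family of sets of dimension at most one. Apply Lemma~\ref{l:det} to them. Apart from $O(N^{1/2+3\epsilon})$ exceptions, the degenerate pairs lie on $O(N^{2\epsilon})$ lines.

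A line on which $n$ is constant contributes one degree. On any other line, apply Lemma~\ref{l:det} to the graph of $n\mapsto\Phi_K(n,\sigma n+\beta)$. Apart from $O(N^{1/2+2\epsilon})$ exceptions, the points $(n,j)$ lie on $O(N^\epsilon)$ lines $j=l(n)$. By Lemma~\ref{l:line}, each of these carries $O(N^{1-c_1})$ of them.

The number of degrees in (3) is therefore
\[
O\bigl(N^{1/2+4\epsilon}+N^{1-c_1+3\epsilon}\bigr)=O(N^{1-c_1/2}).
\]
This proves Theorem~\ref{t:block}.

The ranges (1) and (2) contribute at most $2N^{1/3+\eta+3/5}\le2N^{0.94}$ degrees in $[N,2N]$. Together with (3), they cover all $2\le m\le2n-2$. Summing over dyadic intervals gives the bound in Theorem~\ref{t:main}.

Finally, an $L^2$ Jacobi field is bounded, by elliptic regularity. No nonzero combination of the three symmetry fields lies in $L^2(\R^2)$. So \eqref{ker} implies $\ker_{L^2}\mathcal L_n=\{0\}$.
\end{proof}

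\end{document}
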